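\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Abar}{{\overline{A}}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\Lbar}{{\overline{L}}}
\newcommand{\Mbar}{{\overline{M}}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bN}{{\mathbf N}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\Poi}{{\mathcal P}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\tensor}{\otimes}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\End}{\operatorname{End}}
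\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\slope}{\operatorname{sl}}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Mordell-Lang plus Bogomolov with the optimal radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Theorem}

Let $A$ be a semiabelian variety over $\Qbar$, given as an extension
$\pi: A \to A_0$ of an abelian variety by $\G_m^r$.
Thus $A$ is the fiber product of the $\G_m$-torsors attached to some
$Q_1,\dots,Q_r \in \Pic^0 A_0$.
At each place $w$ of $\Qbar$, the logarithms of the canonical metrics of
the $Q_j$ give a homomorphism $\lambda_w: A(\Qbar) \to \R^r$.
Let $|\cdot|^2$ be the N\'eron-Tate height of a symmetric ample line bundle
$\Theta_0$ on $A_0$, and put
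$$h(x) = |\pi x|^2 + \frac12 \int \|\lambda_w(x)\|_1 \, dw,$$
where $\int dw$ is the usual normalized sum over the places of a large
enough number field.
On $A_0 \times \G_m^r$ this is the N\'eron-Tate height plus the Weil heights
of the coordinates.
The function $\sqrt h$ is even, subadditive, and invariant under
translation by torsion points.

Let $X$ be a closed subvariety of $A$. (All varieties are integral.)
For $\gamma \in A(\Qbar)$, the {\em essential minimum} of $X-\gamma$ is
$$\mu(X-\gamma) = \sup_Z \ \inf_{x \in (X \setminus Z)(\Qbar)} h(x-\gamma),$$
where $Z$ runs over the proper closed subsets of $X$.
It is the critical radius for one ball around $\gamma$:
larger balls meet $X$ in a Zariski dense set, and smaller ones do not.
We show that balls of almost this radius can be placed around all the points
of a group of finite rank at once.
For a subgroup $\Gamma \subset A(\Qbar)$, define
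$$\Sigma(\Gamma,\delta) = \bigcup_{\gamma \in \Gamma}
\{\, x \in X(\Qbar) \mid h(x-\gamma) < (1-\delta)\,\mu(X-\gamma) \,\}.$$

\begin{theorem}
Let $0<\delta<1$.
\begin{itemize}
\item[1)] If $\Gamma$ has finite rank, then $\Sigma(\Gamma,\delta)$
is not Zariski dense in $X$.
\item[2)] If $X$ has finite stabilizer, then there is a proper closed subset
$Z \subset X$, independent of $\Gamma$, such that
$\Sigma(\Gamma,\delta) \setminus Z$ has bounded height for every $\Gamma$
of finite rank.
\end{itemize}
\end{theorem}

The radius cannot be improved: a remark after the proof shows that
part~1) is false for $\delta=0$.

Here is how this compares with what was known.
Call a translate of a semiabelian subvariety a {\em coset},
and suppose that $X$ is not one.
For $A$ isogenous to $A_0 \times \G_m^r$, Poonen~\cite{poonen} proved
that the balls of some small constant radius $\epsilon$ around the points
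of a finitely generated group meet $X$ in a nondense set.
(His height is the pullback of ours by the isogeny, which makes no difference.
His theorem also covers cosets, where it reduces to Northcott's theorem in a
quotient of $A$.)
He and Zhang~\cite{zhangdivision} extended this to groups of finite rank,
and R\'emond~\cite{remond} to all semiabelian varieties.
When the stabilizer is finite, Evertse~\cite{evertsetori} for tori and
R\'emond in general allow a radius $\epsilon(1+h(\gamma))$,
again for some small $\epsilon$.
These nondensity statements follow from our theorem and
Lemma~\ref{growth} below.
Later work has sought uniformity (Ge~\cite{ge}; see also \cite{ggk} and
\cite{hly}) and analogues over function fields (Liu~\cite{liu}),
rather than the true size of the balls.

The closest predecessor we know is the theorem of Evertse and Ferretti
on twisted heights~\cite[Theorem~2.1]{ef}.
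For a torus and large $\gamma$, it yields a radius asymptotic to
the normalized height of the variety $X-\gamma$.
That height is an average. It is at most $\mu(X-\gamma)$,
and it can be smaller by a fixed factor.

The proof has two halves.
The first bounds a twisted height from below by the least of such averages
over all subvarieties.
It follows the method of Vojta~\cite{vojta} and Faltings~\cite{faltings},
with the law of large numbers used as by Faltings and W\"ustholz~\cite{fw}.
The second half passes from averages to the essential minimum.
We construct one blow-up, independent of the size of $\gamma$,
on which no subvariety has average much below the essential minimum;
its center is the exceptional set.
The use of Harder-Narasimhan theory here is inspired by~\cite{fw},
the translation trick by the continuous global generation of
Pareschi and Popa~\cite{pp},
and the final variation by the orthogonality estimate of~\cite{bdpp}.
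We use the Bogomolov conjecture for semiabelian varieties,
proved by David and Philippon~\cite{dp}, but not the Mordell-Lang conjecture.
The height bound in part~2) is not effective.

The last section applies the theorem to cones around $\Gamma$
and computes the critical radius asymptotically when $A$ is abelian.

\section{Proof}

For a real function $\phi$ on the $\Qbar$-points of a variety,
$\ess \phi$ denotes its essential minimum.
Adelic line bundles are those of~\cite{zhangsmall}, written additively.
A real number $c$ stands for a trivial bundle with constant metrics and
height $c$.
{\em Nef} means semipositive with nonnegative height;
intersection numbers of nef bundles are nonnegative.
The {\em index} with respect to $(d_1,\dots,d_m)$ of a power series in $m$
blocks of variables is the least value of $\sum |\kappa_i|/d_i$
on its monomials $z_1^{\kappa_1} \cdots z_m^{\kappa_m}$.
We use the following results, where $V$ is projective of dimension $d$.

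\begin{itemize}
\item[(Z)] (Zhang~\cite[Theorem~1.10]{zhangsmall})
If $\Mbar$ is semipositive on $V$ and $M$ is ample, then
$$\ess h_{\Mbar} \ge \frac{\Mbar^{d+1}}{(d+1)M^d}
\ge \frac{\ess h_{\Mbar} + d \inf h_{\Mbar}}{d+1}.$$
The middle term is the {\em normalized height} of $V$.
\item[(B)] (Balla\"y~\cite[Theorem~1.1]{ballay})
If $\Lbar$ is semipositive and $L$ is big, then $\Lbar - \ess h_{\Lbar}$
is pseudo-effective on the normalization of $V$. Hence
$\Mbar^d \cdot \Lbar \ge M^d \ess h_{\Lbar}$ for every nef $\Mbar$.
\item[(P)] (The product theorem~\cite[\S3]{faltings}, \cite{evertseproduct})
Given $m$, $d$, and $\sigma>0$, there exists $C_1$ as follows.
Let $\Phi \ne 0$ be a polynomial over $\Qbar$ in $m$ blocks of $d$ variables,
of degree at most $d_i$ in the $i$-th block, where $d_i/d_{i+1} \ge C_1$.
If $\Phi$ has index at least $\sigma$ at an algebraic point $(u_1,\dots,u_m)$,
then some $u_i$ is a zero of a polynomial $Q \ne 0$ with $\deg Q \le C_1$ and
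$d_i h(Q) \le C_1 (h(\Phi)+\sum d_j)$.
\end{itemize}
The height of a polynomial is the projective Weil height of its coefficients.

Fix an embedding $\Qbar \subset \C$, a nonempty finite set $S$, and an abelian
variety $B$ with a symmetric ample line bundle $\Theta$.
Write $\langle x,x \rangle = |x|^2$ for its N\'eron-Tate height,
and give $\Lie B_\C$ the Hermitian form of $\Theta$.
We identify $\NS(B)_\R$ with the self-adjoint part of $\End(B)_\R$,
so that the class $\alpha$ has quadratic height $\langle \alpha x,x \rangle$.
Let $\Poi$ be the bundle on $B \times B$ obtained by pulling back $\Theta$
by subtraction and dividing by its pullbacks from the two factors.
Its canonical height is $-2\langle x,y \rangle$.

A {\em twist} consists of a point $p \in B(\Qbar)$ and functions
$w \mapsto \iota(w) \in S$ and $w \mapsto \tau_w \ge 0$ on the places of some
number field, with $\tau$ finitely supported.
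A {\em shape} consists of numbers $\nu_v \ge 0$ for $v \in S$ and a linear
form $\Delta$ on $\NS(B)_\R$ that is nonnegative on the positive semidefinite
cone. The shape is {\em positive} if $\Delta$ vanishes on that cone only at $0$.
The shape of a twist is given by
$$\nu_v = \int_{\iota(w)=v} \tau_w \, dw, \qquad
\Delta(\alpha) = \langle \alpha p,p \rangle.$$

Let $Y$ be a projective variety with a morphism $f: Y \to B$.
A {\em system} $\bM$ on $Y$ consists of a line bundle $M$,
sections $s_0,\dots,s_N$ generating it,
integers $c_{v,i} \ge 0$ for $v \in S$ (the $v$-{\em weights} of the $s_i$),
and an integer $q \ge 0$ (the {\em level}).
It is {\em very ample} if the $s_i$ embed $Y$ in $\PP^N$.
To tensor two systems, multiply the sections and add the weights and levels.
Given a twist and an integer $t \ge 1$, put
$$h_{\bM,t}(y) = \int \log \max_i
\bigl( |s_i(y)|_w \exp(t^2 \tau_w c_{\iota(w),i}) \bigr) \, dw
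- 2qt \langle f(y),p \rangle.$$
This is additive in $\bM$.
It is the height of a semipositive adelic bundle $\overline{\bM}_t$,
namely the sum of $M$ with the indicated metrics and $qP_{tp}$ with its
canonical metrics, where $P_a = f^*(\Poi|_{B \times a})$.
If $M$ is ample, with Weil height $h_M$ defined by the $s_i$, then
$|f(y)|^2 = O(h_M(y)+1)$, so
\begin{equation}
\label{coercive}
h_{\bM,t} \ge \tfrac12 h_M - Ct^2,
\end{equation}
with $C$ depending only on $\bM$ and on an upper bound for $|p|$.

Suppose that $\bM$ is very ample, and let $V \subset Y$ be a closed subvariety
of dimension $d$.
Let $R_l(V)$ be the degree $l$ part of its homogeneous coordinate ring.
Take a monomial basis of $R_l(V)$ of largest total $v$-weight, and let
$e_v(V)$ be the limit as $l \to \infty$ of its mean weight divided by $l$.
By Mumford~\cite[Proposition~2.11]{mumford} the limit exists, and
$(d+1) \deg V \cdot e_v(V)$ is the Chow weight of $V$, that is,
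the largest weight of a monomial in its Chow form.

Let $\omega$ be the Fubini-Study form.
At a smooth point $y \in V(\C)$, let $J_y = df_y \, df_y^*$,
where $df_y: T_yV \to \Lie B_\C$.
These semidefinite endomorphisms are bounded independently of $V$ and $y$,
since $Y(\C)$ is compact and $f$ extends locally to $\PP^N(\C)$.
Given a shape, define
$$\Pi_V = \frac{1}{\deg V} \int_V J_y \, \omega^d, \qquad
e(V,\bM) = \sum_{v \in S} \nu_v e_v(V) - q^2 \Delta(\Pi_V).$$
The next lemma shows that $\Delta(\Pi_V)$ makes sense.
Note that $\Pi_V$ and $e_v(V)$ are bounded independently of $V$, and that
\begin{equation}
\label{trace}
\tr \Pi_V = d \, (f^*\Theta \cdot M^{d-1} \cdot V)/\deg V.
\end{equation}
Let $\DD = M \tensor (f \times 1)^* \Poi^{q}$, a line bundle on $Y \times B$.

\begin{lemma}
\label{average}
The direct image of $c_1(\DD)^{d+1}$ under $V \times B \to B$ is
$-(d+1) q^2 \deg V \cdot \Pi_V$. In particular $\Pi_V \in \NS(B)_\Q$.
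For each twist, the normalized height of $V$ with respect to
$\overline{\bM}_t$ is $e(V,\bM) t^2 + O(t)$.
\end{lemma}

\begin{proof}
On a tangent vector $(u,u')$, the Chern form of $\DD$ takes the value
$$|u|^2 - 2q \operatorname{Re} \langle df_y u,u' \rangle
= |u - q\, df_y^* u'|^2 - q^2 \langle J_y u',u' \rangle.$$
Integrating its $(d+1)$-st power over $V$ gives the first claim.
Taking $q=1$ gives the second.

The canonical metrics of $P_{tp}$ have curvature zero, so intersection numbers
involving $P_{tp}$ do not depend on the metrics of $M$.
Hence we may treat the cases $p=0$ and $\tau=0$ separately and add the results.
If $p=0$, then $\overline{\bM}_t^{d+1} \cdot V$ is, up to $O(1)$,
the correspondingly twisted height of the Chow form.
This is $t^2$ times the sum of the Chow weights with coefficients $\nu_v$,
up to $O(1)$.
If $\tau=0$, it is the value at $tp$ of a Weil height for the Deligne pairing
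$\langle \DD,\dots,\DD \rangle$ on $B$, whose class we have just computed.
(See~\cite[\S1]{zhangheights} for both descriptions.)
\end{proof}

\begin{lemma}
\label{roth}
Fix a twist and a very ample system $\bM$ on $Y$. Let $e_0$ be the infimum of
$e(V,\bM)$ over all closed subvarieties $V \subset Y$.
Then $\inf h_{\bM,t} = e_0 t^2 + o(t^2)$.
\end{lemma}

\begin{proof}
The upper bound follows from (Z) and Lemma~\ref{average}.
If the lower bound fails, there are $\epsilon>0$, integers $t_n \to \infty$,
and points $y_n$ with
\begin{equation}
\label{bad}
h_{\bM,t_n}(y_n) \le (e_0-3\epsilon) t_n^2.
\end{equation}
Replacing $p$ by $qp$, we may take $q=1$.
In this proof $h$ denotes the Weil height, and $Y \subset \PP^N$.
By~\eqref{coercive}, $h(y_n)=O(t_n^2)$.

{\em Step 1: minimal subvarieties through the $y_n$.}
This step is Faltings' descent, phrased with an ultrapower as in the theory of
globally valued fields~\cite{gvf}.
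Fix a nonprincipal ultrafilter on the indices $n$;
limits and ``almost all'' refer to it.
In the ultrapower of $\Qbar$, the sequences $(a_n)$ with $h(a_n)/t_n^2 \to 0$
form an algebraically closed subfield $K$.
Let $V \subset Y_K$ be the smallest closed $K$-subvariety containing the point
$(y_n)$, and let $d = \dim V$.
Representing the coefficients of its equations by sequences gives,
for almost all $n$, a $d$-dimensional subvariety $V_n \subset Y$ through $y_n$.
If $d=0$, then $h(y_n)/t_n^2 \to 0$, so
$h_{\bM,t_n}(y_n)/t_n^2 - e(\{y_n\},\bM) \to 0$, contrary to~\eqref{bad}.
Thus $d \ge 1$.

Let $\Pi = \lim \Pi_{V_n}$.
Choose numbers $e'_v < \lim e_v(V_n)$ and a positive definite
$\beta \in \NS(B)_\Q$ such that $\beta^{-1}-\Pi$ is positive definite and
\begin{equation}
\label{choice}
\sum \nu_v e'_v - \langle \beta^{-1}p,p \rangle \ge e_0 - \epsilon.
\end{equation}
For some integer $b \ge 1$, the class $b\beta$ contains a symmetric very ample
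bundle $\BB$. Let $\theta=(\theta_j)$ be a basis of its sections.

Choose linear forms $\ell_0,\dots,\ell_d$ over $\Z$ with no common zero on $V$.
Put $u=(\ell_1/\ell_0,\dots,\ell_d/\ell_0)$ and $\xi_j=s_j/\ell_0$.
Each $\xi_j$ has a monic minimal polynomial $G_j \in K[u][U]$ on $V$,
which we represent by a sequence $G_{j,n}$.
The point $(y_n)$ is generic on $V$, so the following hold for almost all $n$.
The $\ell_i$ define a finite map $V_n \to \PP^d$ of a fixed degree $D$;
we have $G_{j,n}(u,\xi_j)=0$ on $V_n$;
neither $\ell_0$ nor any $\partial_U G_{j,n}(u,\xi_j)$ vanishes at $y_n$;
and $\xi_j(y_n) \ne 0$ unless $\xi_j=0$ on $V_n$.
Hence $z=u-u(y_n)$ is a system of local coordinates on $V_n$ at $y_n$.

There are $\rho_{n,w} \ge 1$ with $\int \log \rho_{n,w} \, dw = O(t_n^2)$
such that the series $\xi_j(z)$ converge for $\|z\|_w < 1/\rho_{n,w}$ and
satisfy there
\begin{equation}
\label{eisenstein}
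|\xi_j(z)|_w \le \max(1,|2|_w) \, |\xi_j(y_n)|_w.
\end{equation}
Indeed, substituting $\xi_j=\xi_j(y_n)(1+x)$ in $G_{j,n}$ gives an equation
$x=Q(z,x)$. Here $Q$ has bounded degree, its coefficients have height
$O(t_n^2)$, and the monomials $1$ and $x$ do not occur.
Let $C_w$ be the maximum of $1$ and the absolute values of these coefficients,
multiplied by a large constant if $w$ is archimedean.
For $\|z\|_w<C_w^{-2}$, the map $x \mapsto Q(z,x)$ contracts the disc
$|x|_w \le C_w\|z\|_w$, and~\eqref{eisenstein} follows.

{\em Step 2: many sections.}
Let $m$ be large and $\eta>0$ small; $m$ will be fixed first.
Choose indices $n_1,\dots,n_m$ as in Step~1, and write $t_i$, $y_i$, $V_i$
for $t_{n_i}$, $y_{n_i}$, $V_{n_i}$.
We arrange that $\Pi_{V_i}$ and $e_v(V_i)$ are within $\eta$ of their limits,
and that
$$\eta t_1^2 \ge 1, \qquad \eta t_{i+1}^2 \ge t_i^2, \qquad
h(G_{j,n_i}) \le \eta t_i^2.$$
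Put $T=t_1 \cdots t_m$ and $a_i=T/t_i$. On $\prod V_i$ define
$\psi(x_1,\dots,x_m) = \sum a_i f(x_i)$ and
$$\NN = \OO(mba_1^2,\dots,mba_m^2), \qquad \VV = \NN \tensor \psi^*\BB^{-1}.$$
Let $l$ be an integer, large compared with all these choices.
Put $d_i=lmba_i^2$ and $\Lambda=lmbT^2$, so that $d_it_i^2=\Lambda$ for all $i$.
Let $R=H^0(\NN^l)=\bigotimes R_{d_i}(V_i)$.

At a smooth point $(x_i)$, the eigenvalues other than $1$ of the Chern form of
$\VV$ with respect to that of $\NN$ are those of
\begin{equation}
\label{matrix}
1 - \beta^{1/2} \Bigl( \frac1m \sum J_{x_i} \Bigr) \beta^{1/2}.
\end{equation}
For the normalized volume form of $\NN$, the $J_{x_i}$ are independent
bounded random matrices with means $\Pi_{V_i}$.
The matrix $1-\beta^{1/2}\Pi\beta^{1/2}$ is positive definite.
By Chebyshev's inequality, \eqref{matrix} therefore exceeds a positive
constant outside a set of measure $O(1/m)$.
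Its determinant is bounded everywhere, independently of $m$.
Demailly's Morse inequality~\cite{demailly}, applied on a resolution, says that
$$h^0(\VV^l) \ge \frac{l^{md}}{(md)!} \int c_1(\VV)^{md} - o(l^{md}),$$
the integral being over the points where $c_1(\VV)$ has at most one negative
eigenvalue.
So for large $m$ we have $h^0(\VV^l) \ge 2c \dim R$,
with $c>0$ independent of $m$, $\eta$, and the $n_i$.

For each $v$, take monomial bases of the $R_{d_i}(V_i)$ of largest $v$-weight.
Their products form a basis of $R$.
Call such a product $v$-{\em good} if the $v$-weights $k_i$ of its factors
satisfy $\sum k_i/d_i \ge me'_v$.
By Chebyshev's inequality again, the $v$-good products span a subspace
$R^v$ of codimension $O(1/m) \dim R$.
The number of pairs $(j,v)$ is independent of $m$.
We can therefore fix $m$ so that
$$W = \{\, s \in H^0(\VV^l) \mid
s \cdot \psi^*\theta_j^l \in R^v \text{ for all } j,v \,\}$$
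has dimension at least $c \dim R$.
From now on, constants $C$ may depend on $m$, but not on $\eta$, the $n_i$,
or $l$.

{\em Step 3: a small section.}
Sending $s$ to the tuple $F_{j,v}=s \cdot \psi^*\theta_j^l$ identifies $W$
with the space of tuples $F=(F_{j,v})$, with $F_{j,v}$ a linear combination of
$v$-good products, such that
$$F_{j,v} \, \psi^*\theta_{j'}^l = F_{j',v'} \, \psi^*\theta_j^l
\quad \text{on } \textstyle\prod V_i$$
for all $j,j',v,v'$.
It is enough to impose these equations on a Zariski dense set.
We use the points $(x_i)$ at which all the coordinates $u$ are roots of unity.
They satisfy $h(x_i) \le C\eta t_i^2$, so $|\psi(x)|^2 \le C\eta T^2$.
Thus $W$ is cut out by linear equations of height at most $C\eta\Lambda$,
in at most $C \dim W$ unknowns.
The height of the subspace $W$ is then at most $C\eta\Lambda \dim W$.
By Siegel's lemma~\cite{bv}, a subspace defined over a number field has a
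nonzero vector whose height is at most the height of the subspace divided by
its dimension, plus a constant depending on the field.
Our field does not depend on $l$. So there is $s \ne 0$ in $W$ with
$h(F) \le C\eta\Lambda$.

{\em Step 4: the index is large.}
Let $\sigma$ be the index of $s$ at $y=(y_1,\dots,y_m)$ with respect to $(d_i)$,
attained at the monomial $z^\kappa$.
Let $g_j$ be the coefficient of $z^\kappa$ in $F_{j,v}(\xi(z))$.
By minimality of $\kappa$, the vector $(g_j)$ is a nonzero multiple of
$(\theta_j^l(\psi(y)))$, and it does not depend on $v$.
At a place $w$ we take $v=\iota(w)$ and put
$$H_{i,w} = \max_j |\xi_j(y_i)|_w \exp(t_i^2 \tau_w c_{v,j}).$$
Since $d_it_i^2=\Lambda$, the value of a $v$-good product at $y$ has absolute
value at most $\exp(-m\Lambda\tau_w e'_v) \prod H_{i,w}^{d_i}$.
Now apply~\eqref{eisenstein} and Cauchy's inequality, and integrate over $w$.
As $\sum d_i \le m\eta\Lambda$ and $\sum |\kappa_i| t_i^2 = \sigma\Lambda$,
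we get
$$l \, h(\theta(\psi(y))) \le \sum_i d_i \int \log H_{i,w} \, dw
- m\Lambda \sum_v \nu_v e'_v + C(\sigma+\eta)\Lambda.$$
The left side is $m\Lambda \langle \beta x,x \rangle + O(l)$, where
$x=\frac1m \sum f(y_i)/t_i$. Moreover $l \le \eta\Lambda$ and
$\langle \beta x,x \rangle \ge
2\langle x,p \rangle - \langle \beta^{-1}p,p \rangle$.
Dividing by $m\Lambda$ gives
$$\sum_v \nu_v e'_v - \langle \beta^{-1}p,p \rangle
\le \frac1m \sum_i \frac{h_{\bM,t_i}(y_i)}{t_i^2} + C(\sigma+\eta).$$
By \eqref{bad} and \eqref{choice}, $\sigma \ge \epsilon/C$ once $\eta$ is small.

{\em Step 5: contradiction.}
Take an $F_{j,v}(\xi)$ that is nonzero on $\prod V_i$, and let $\Phi$ be its
norm under $\prod V_i \to (\PP^d)^m$.
This is a nonzero polynomial in $m$ blocks of variables $u$,
of degree at most $D^m d_i$ in the $i$-th.
It is divisible by $F_{j,v}(\xi)$ in the local ring at $y$,
so its index at $u(y)$ with respect to $(D^m d_i)$ is at least $\sigma/D^m$.
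On the $w$-adic unit polydisc, the roots of the monic polynomials
$G_{j,n_i}(u,U)$ are bounded in terms of their coefficients.
This bounds $\Phi$ there, and gives $h(\Phi) \le C\eta\Lambda$.

For small $\eta$, (P) now gives an $i$ and a polynomial $Q \ne 0$ vanishing at
$u(y_i)$, with $\deg Q \le C_1$ and $h(Q) \le C\eta t_i^2$.
Here $C_1$ is independent of $\eta$ and the $n_i$.
But there is $\eta_0>0$ such that, for almost all $n$, every nonzero polynomial
of degree at most $C_1$ vanishing at $u(y_n)$ has height at least
$\eta_0t_n^2$. Otherwise the coordinates of $(u(y_n))$ would be algebraically
dependent over $K$.
Choosing the $n_i$ among these $n$, and $\eta<\eta_0/C$, we get a contradiction.
\end{proof}

We turn to the second half of the argument.
Fix a shape, and let $F$ now denote the function field of $B$.
A {\em filtered space} is the generic fiber $E$ of a torsion-free coherent
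sheaf on $B$, together with that sheaf and, for each $v \in S$, a filtration
$E=E_v^0 \supset E_v^1 \supset \cdots$ ending in $0$.
A morphism is an $F$-linear map that is regular in codimension one and
respects the filtrations.
Subspaces, quotients, direct sums, and tensor products inherit this structure.
Put
$$\deg E = \Delta(c_1(E)) + \sum_v \nu_v \sum_{j \ge 1} \dim E_v^j,
\qquad \slope E = \deg E/\dim E.$$
Let $\slope_{\max}E$ be the largest slope of a nonzero subspace, and
$\slope_{\min}E$ the least slope of a nonzero quotient.
Effective divisors on $B$ have semidefinite classes,
so a bijective morphism cannot lower the degree.
For $a \in B(\Qbar)$, the pullback $E^{(a)}$ by translation has the same slopes
as $E$.

Filtered spaces are adelic vector bundles in the sense of Chen and Moriwaki.
The places are the prime divisors $D$ of $B$, with mass $\Delta(D)$,
and one trivial absolute value of mass $\nu_v$ for each $v$.
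None is archimedean, so \cite[\S4.3 and Corollary~5.6.2]{cm} gives:
\begin{itemize}
\item[(HN)] Each $E \ne 0$ has a subspace $U \ne 0$ with
$\slope_{\min}U=\slope_{\max}E$. Moreover
$\slope_{\min}(E \tensor E') \ge \slope_{\min}E+\slope_{\min}E'$.
\end{itemize}

Let $\bM$ be a very ample system and $V$ a closed subvariety.
Let $\fa_{v,l}^j \subset \OO_V$ be the integral closure of the base ideal of
the monomials of degree $l$ and $v$-weight at least $j$.
These ideals increase with $l$, and
$\fa_{v,l}^j \fa_{v,l'}^{j'} \subset \fa_{v,l+l'}^{j+j'}$.
We make $E_l(V,\bM)=H^0(V_F,\DD^l)$ a filtered space using the direct image of
$\DD^l$ on $B$ and the subspaces $H^0(V_F,\fa_{v,l}^j\DD^l)$.

\begin{lemma}
\label{slopes}
As $l \to \infty$, $\frac1l \slope E_l(V,\bM) \to e(V,\bM)$.
\end{lemma}

\begin{proof}
By asymptotic Riemann-Roch for $V \times B \to B$ and Lemma~\ref{average},
the term $\Delta(c_1)$ contributes $-q^2\Delta(\Pi_V)$ to the limit.
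It remains to show that the mean $v$-weight is $le_v(V)+o(l)$.

First consider $H^0(V,M^l)$, filtered by the same ideals.
Let $V'$ be the normalized closure of the graph of
$$V \times {\mathbf A}^1 \dashrightarrow \PP^N, \qquad
(y,z) \mapsto (s_i(y)z^{-c_{v,i}})_i.$$
It is proper over $\PP^N \times {\mathbf A}^1$, so
$\bigoplus_{l \ge 0} H^0(V',\OO(l))$ is a finite module over the ring
generated by $z$ and the $s_iz^{-c_{v,i}}$.
The elements $sz^{-j}$ with $s \in H^0(V,\fa_{v,l}^jM^l)$ span a submodule,
which is then finitely generated too.
Since $H^0(V,M^l)=R_l(V)$ for large $l$, it follows that for large $l$ each
such $s$ is a combination of monomials of weight at least $j-O(1)$.
So the mean weight of $H^0(V,M^l)$ is $le_v(V)+o(l)$.

There is $l_0$ such that $M^{l_0} \tensor P$ is globally generated for all
$P \in f^*\Pic^0B$, over any extension field:
it suffices that $M^{l_0} \tensor f^*\Theta^{-2}$ be globally generated.
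Multiplication by sections of such bundles gives injections
$$H^0(V_F,M^{l-l_0}) \to E_l(V,\bM) \to H^0(V_F,M^{l+l_0})$$
respecting the filtrations.
Hence the three dimensions have the same leading term, and so do the three
total weights.
\end{proof}

Let $\bL$ be a very ample system on $Y$, with bundle $L$, weights $c_{v,i}$,
and level $q$. Define
$$\zeta = \limsup_{l \to \infty} \tfrac1l \slope_{\max} E_l(Y,\bL).$$
Evaluation at finitely many points of $Y(\Qbar)$ embeds the direct image of
$\DD^l$ in a sum of numerically trivial line bundles,
so $\Delta(c_1) \le 0$ on all its subsheaves. Thus
\begin{equation}
\label{zeta}
e(Y,\bL) \le \zeta \le \sum_v \nu_v \max_i c_{v,i}.
\end{equation}

\begin{lemma}
\label{blowup}
Let $\epsilon>0$. There exist an ideal $\fb \ne 0$ on $Y$, with blow-up $Y'$,
an integer $l \ge 1$, and a very ample system $\bM$ on $Y'$ with bundle
$\fb\OO_{Y'} \tensor L^l$, level $lq$, and weights at most $l \max c_{v,i}$,
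such that:
\begin{itemize}
\item[1)] For every twist, $h_{\bM,t} \le l\,h_{\bL,t}+O(1)$ outside the zero
locus of $\fb$, uniformly in $t$.
\item[2)] $e(V,\bM) \ge l(\zeta-\epsilon)$ for every closed subvariety
$V \subset Y'$.
\item[3)] $e(Y',\bM^a \tensor \bL^b) \le (al+b)\zeta$ for all $a \ge 1$ and
$b \ge 0$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $l_0$ so that $L^{l_0-1} \tensor P$ is globally generated for all
$P \in f^*\Pic^0B$, over any extension field.
Let $E$ be $E_{l_0}(Y,\bL)$ with all weights changed to $0$.
By (HN), there are a large $l_1$ and a nonzero $U \subset E_{l_1}(Y,\bL)$ with
\begin{equation}
\label{nearmax}
\slope_{\min}U+\slope_{\min}E \ge l(\zeta-\epsilon),
\qquad \text{where } l=l_0+l_1.
\end{equation}
For $a \in B(\Qbar)$, the translate $U^{(a)}$ is a space of sections of
$\DD^{l_1} \tensor P_a^{l_1q}$ on $Y_F$.
Let $\fb_v^j$ be the sum over all $a$ of the base ideals of the
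$(U_v^j)^{(a)}$.
This ideal is stable under $B(\Qbar)$, which acts on $F$ with fixed field
$\Qbar$. So it comes from an ideal on $Y$, which we denote in the same way.
It is contained in the ideal $\fa_{v,l_1}^j$ of $\bL$.
By the choice of $l_0$, the sheaf $\fb_v^jL^{l-1}$ is globally generated
over $F$, and hence over $\Qbar$.

Let $\fb=\fb_v^0$, which does not depend on $v$.
As the sections of $\bM$, take the union of bases of the spaces
$H^0(Y,\fb_v^jL^l)$.
The $v$-weight of such a section is the largest $j$ for which it lies in
$\fb_v^jL^l$.
These sections embed $Y'$, because $\fb L^{l-1}$ is globally generated and $L$
is very ample.

1) A section of $\bM$ of $v$-weight $j$ lies in $\fa_{v,l}^jL^l$.
So at each place $w$ it is bounded by a constant $C_w$ times the largest of the
monomials of $\bL$ of degree $l$ and $v$-weight at least $j$,
with $C_w=1$ over almost all primes. The claim follows on integrating.

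2) The twists by $\Pic^0$ cancel in $U^{(l_0a)} \tensor E^{(-l_1a)}$,
so multiplication defines a map
$$U^+ := \bigoplus_a U^{(l_0a)} \tensor E^{(-l_1a)} \longrightarrow
E_1(Y',\bM),$$
where $a$ runs over a finite subset of $B(\Qbar)$.
It is regular in codimension one, since the subscheme of $Y \times B$ defined
by $\fb$ is flat over $B$.
It respects the filtrations, since the sections of $\bM$ of $v$-weight at least
$j$ generate $\fb_v^jL^l$.
As $B(\Qbar)$ is divisible, we can choose the finite set so that the base
ideals of the $U^{(l_0a)}$ add up to $\fb$.
The image then contains the product of $H^0(Y,L)$ with a space generating
$\fb\DD^l \tensor L^{-1}$, so it embeds $Y'_F$.
Therefore $(U^+)^{\tensor n} \to E_n(V,\bM)$ is a surjective morphism for
large $n$.
By (HN) and~\eqref{nearmax}, $\slope E_n(V,\bM) \ge nl(\zeta-\epsilon)$.
Now apply Lemma~\ref{slopes}.

3) For large $n$, the direct image of $\fb^{an}\OO_{Y'}$ is $\fb^{an}$.
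This gives an injection
$$E_n(Y',\bM^a \tensor \bL^b) \longrightarrow E_{n(al+b)}(Y,\bL).$$
It respects the filtrations: monomials of $v$-weight at least $j$ on the left
lie in $\fa_{v,n(al+b)}^j$ on the right, and integral dependence can be tested
on $Y'$.
Apply Lemma~\ref{slopes} and the definition of $\zeta$.
\end{proof}

\begin{lemma}
\label{twisted}
Suppose that $f: Y \to B$ is finite and that $d=\dim Y \ge 1$.
Let $\bL$ be a very ample system of level $q \ge 1$,
let $\Omega$ be a compact set of positive shapes, and let $\epsilon>0$.
There is a proper closed $Z \subset Y$ such that, for every twist with shape
in $\Omega$ and all sufficiently large $t$ (depending on the twist),
$$h_{\bL,t} \ge \ess h_{\bL,t} - \epsilon t^2 \quad \text{outside } Z.$$
\end{lemma}

\begin{proof}
Constants $C$ will depend only on $Y$, $f$, $\bL$, and $\Omega$.
By~\eqref{zeta}, $|\zeta| \le C$ on $\Omega$.
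Let $b \ge 2$ be an integer.
Fix a shape in $\Omega$, and apply Lemma~\ref{blowup} with $b^{-2}$ in place of
$\epsilon$. Put $\bN=\bM^{b-1} \tensor \bL^l$.
The numbers $e(V,\bM)$ are linear in the shape, with coefficients bounded
independently of $V$. Keeping $\zeta$ fixed, we thus have
\begin{equation}
\label{nearby}
\inf_V e(V,\bM) \ge l(\zeta-2b^{-2}), \qquad e(Y',\bN) \le bl(\zeta+b^{-2})
\end{equation}
on a neighborhood of the chosen shape.
By compactness, it suffices to treat twists with shape in this neighborhood.

Let $\zeta'=\zeta-3b^{-2}$, and consider on $Y'$ the adelic $\Q$-bundles
$$\Mbar = \tfrac1l \overline{\bM}_t - \zeta't^2, \qquad
\Lbar = \overline{\bL}_t - \zeta't^2.$$
Their underlying classes $M$ and $L$ are nef, and $L-M$ is effective.
Hence $M^jL^{d-j} \le L^d$ for all $j$.
We also have $M^d \ge 1/C$.
Indeed, \eqref{nearby} for $V=Y'$ and the bound on the weights give
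$l^2q^2\Delta(\Pi_{Y'}) \le Cl$, so $l \tr \Pi_{Y'} \le C$.
By \eqref{trace} and the Khovanskii-Teissier inequality,
$$C \ge \frac{f^*\Theta \cdot M^{d-1}}{M^d}
\ge \Bigl( \frac{(f^*\Theta)^d}{M^d} \Bigr)^{1/d},$$
and $(f^*\Theta)^d>0$ since $f$ is finite on $Y$.

Let $t$ be large. By Lemma~\ref{roth} and~\eqref{nearby}, $\Mbar$ is nef.
Part~1) of Lemma~\ref{blowup} then gives
\begin{equation}
\label{lower}
h_{\bL,t} \ge \zeta't^2-O(1) \quad \text{outside the zero locus of } \fb.
\end{equation}
On the other hand, Lemma~\ref{average} for $\bN$ and~\eqref{nearby} give
$$\bigl( (1-b^{-1})\Mbar + b^{-1}\Lbar \bigr)^{d+1} \le Cb^{-2}t^2.$$
Expand the left side. We have $\Mbar^{d+1} \ge 0$.
By~\eqref{coercive}, $\Lbar+Ct^2$ is nef, so for $j \ge 2$,
$$\Mbar^{d+1-j} \Lbar^j \ge -jCt^2 M^{d+1-j}L^{j-1} \ge -jCt^2 L^d.$$
These terms have coefficients $O(b^{-2})$.
It follows that $\Mbar^d \cdot \Lbar \le Ct^2/b$.
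By (B) and the lower bound for $M^d$,
\begin{equation}
\label{upper}
\ess h_{\bL,t} \le (\zeta'+C/b)\,t^2.
\end{equation}
For $b$ large, \eqref{lower} and \eqref{upper} prove the lemma.
\end{proof}

We now return to $X \subset A$ and the canonical height $h$.
If $\Gamma$ has finite rank, then the restrictions of the $\lambda_w$ to
$\Gamma$ depend only on the place under $w$ in a fixed number field,
and vanish for all but finitely many such places.
Also $h$ extends to a continuous function on $\Gamma \tensor \R$
vanishing only at $0$.

\begin{lemma}
\label{large}
Suppose $d=\dim X \ge 1$, and let $\epsilon>0$.
There is a proper closed $Z \subset X$ such that, for every $\Gamma$ of finite
rank and all $\gamma \in \Gamma$ of sufficiently large height,
$$h(x-\gamma) \ge \mu(X-\gamma)-\epsilon h(\gamma)
\quad \text{for all } x \in (X \setminus Z)(\Qbar).$$
\end{lemma}

\begin{proof}
It suffices to prove this for small $\epsilon$, with $C\epsilon$ in the
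conclusion, where $C$ is independent of $\epsilon$ and $\Gamma$.
Let $\Abar$ be the fiber product of the $\PP^1$-bundles compactifying the
torsors $Q_j$, and let $\Xbar$ be the closure of $X$.
Choose an abelian variety $A_1$ of dimension $d$ and finite maps from $\Xbar$
and $A_1$ to $\PP^d$.
Let $Y$ be a $d$-dimensional component of $\Xbar \times_{\PP^d} A_1$.
It is finite over $\Xbar$, and has a finite map $f$ to $B=A_0 \times A_1$.
Let $\Theta$ be the product of $\Theta_0$ with a symmetric ample bundle on $A_1$.

Choose a finite $S \subset \Z^r$ such that each $u \in \R^r$ satisfies
$\|u-\tau v\|_1 \le \epsilon\|u\|_1$ for some $v \in S$ and
$0 \le \tau \le 2\|u\|_1$.
For $\chi \in \{\pm1\}^r$, the bundle $\Theta_0^2 \tensor Q^{-\chi}$
is globally generated, where $Q^{-\chi}=\bigotimes Q_j^{-\chi_j}$.
As $\chi$ varies and $s$ runs over a basis of its sections, the sections
$x \mapsto s(\pi x) \tensor x^\chi$ generate the ample bundle
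$\pi^*\Theta_0^2 \tensor \OO(\Abar \setminus A)$.
Give them the $v$-weights $\|v\|_1-\chi \cdot v$, take level $2$,
and pull back to get a system $\bL_0$ on $Y$.
We have $\max_\chi \chi \cdot u=\|u\|_1$.
So if $y \in Y(\Qbar)$ lies over $x \in X(\Qbar)$, then
\begin{equation}
\label{dictionary}
\begin{split}
\tfrac12 h_{\bL_0,t}(y) = {}& |\pi x|^2-2t\langle f(y),p \rangle \\
&+ \frac12 \int \|\lambda_w(x)-t^2\tau_w\iota(w)\|_1 \, dw + k_t + O(1),
\end{split}
\end{equation}
with $k_t$ independent of $y$.
Fix a very ample system $\bH$ on $Y$ with weights and level $0$.
Put $\bL=\bL_0^l \tensor \bH$ for some $l \ge 1/\epsilon$.

Since nonzero abelian varieties over $\Qbar$ have infinite rank, there is
$p_1 \in B(\Qbar)$ with $|p_1| \le 1$ that is killed by no nonzero endomorphism.
Let $p_0 \in B(\Qbar) \tensor \R$ with $|p_0| \le 1$.
The determinant of the quadratic form $\alpha \mapsto |\alpha(p_0+sp_1)|^2$
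on $\End(B)_\R$ is a polynomial in $s$, whose degree and positive leading
coefficient do not depend on $p_0$.
Its maximum on $[0,\epsilon]$ is therefore bounded below independently of $p_0$.
So there is $c>0$, independent of $p_0$, such that some $p \in B(\Qbar)$ within
$2\epsilon$ of $p_0$ satisfies
$\langle \alpha p,p \rangle=|\alpha^{1/2}p|^2 \ge c \tr \alpha$
for all semidefinite $\alpha$.
Let $\Omega$ be the compact set of shapes with $\sum \nu_v \le 4$,
$\Delta(1) \le 4$, and $\Delta \ge c \tr$ on the semidefinite cone.
Apply Lemma~\ref{twisted} to $\bL$, $\Omega$, and $\epsilon$,
and let $Z$ be the set of points of $X$ lying under the resulting closed set.

Suppose that $\gamma_n \in \Gamma$ and $h(\gamma_n) \to \infty$.
It suffices to prove the inequality along a subsequence.
Put $t_n=\lfloor \sqrt{h(\gamma_n)} \rfloor$.
We may assume that $\pi\gamma_n/t_n \to p_0$ and
$\lambda_w(\gamma_n)/t_n^2 \to u_w$ for all $w$.
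Then $|p_0| \le 1$ and $\int \|u_w\|_1 \, dw \le 2$.
Approximate $p_0$ by $p$, and $u_w$ by $\tau_w\iota(w)$, as above.
This defines a twist with shape in $\Omega$.
By~\eqref{dictionary}, there are functions
$\phi_n=\frac{1}{2l}h_{\bL,t_n}+\text{constant}$ such that, for large $n$ and
all $y$ over $x \in X(\Qbar)$,
$$|h(x-\gamma_n)-\phi_n(y)| \le C\epsilon \bigl( t_n^2+h(x-\gamma_n) \bigr).$$
Here we used that $|f(y)|^2$ and $h_{\bH,t}(y)$ are $O(h(x)+1)$, and that
$h(x) \le 2h(x-\gamma_n)+2h(\gamma_n)$.
Since $\mu(X-\gamma_n) \le 3t_n^2$ for large $n$, we get
$\ess \phi_n \ge \mu(X-\gamma_n)-C\epsilon t_n^2$.
If $x \notin Z$ and $h(x-\gamma_n) \le \mu(X-\gamma_n)$,
then Lemma~\ref{twisted} gives, after enlarging $C$,
\[
h(x-\gamma_n) \ge \ess\phi_n-C\epsilon t_n^2
\ge \mu(X-\gamma_n)-2C\epsilon t_n^2. \qedhere
\]
\end{proof}

Let $G$ be the identity component of the stabilizer of $X$.
Let $h'$ be a canonical height on $A/G$, defined as in Section~1 and regarded
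also as a function on $A(\Qbar)$. Then $h'=O(h+1)$.
The last lemma is a familiar argument with differences (compare~\cite{bz}).

\begin{lemma}
\label{growth}
If $X$ is not a coset, there is $c>0$ such that
$\mu(X-\gamma) \ge c\,(1+h'(\gamma))$ for all $\gamma \in A(\Qbar)$.
\end{lemma}

\begin{proof}
Let $X_m \subset A^{m-1}$ be the closure of the image of $X^m$ under
$(x_i) \mapsto (x_i-x_m)_{i<m}$.
If $\inf_\gamma \mu(X-\gamma)=0$, then $X_m$ has essential minimum $0$.
By~\cite{dp} it is a coset, and hence a subgroup.
It contains a copy of $X-X$ in each factor, so it contains $A'^{\,m-1}$,
where $A'$ is the group generated by $X-X$.
Thus $m \dim X \ge (m-1) \dim A'$ for all $m$, and $X$ is a coset of $A'$.
Therefore $\inf_\gamma \mu(X-\gamma)>0$.

The variety $X/G$ has finite stabilizer, so for large $m$ its difference map
is generically finite.
Hence $h'(x_m) \le C(1+\sum h'(x_i-x_m))$ on a dense open subset of $X^m$.
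This subset contains a tuple with $h(x_i-\gamma) \le \mu(X-\gamma)+1$
for all $i$.
By subadditivity, $h'(\gamma)=O(\mu(X-\gamma)+1)$.
\end{proof}

\begin{proof}[Proof of Theorem]
If $X$ is a coset, then the translates of any $x \in X(\Qbar)$ by the torsion
of $G$ are dense in $X$. So $h(x-\gamma) \ge \mu(X-\gamma)$, and
$\Sigma(\Gamma,\delta)$ is empty.
Assume that $X$ is not a coset.
If $G=0$, we may take $h'=h$. Then Lemma~\ref{growth}, and Lemma~\ref{large}
with $\epsilon=c\delta$, show that the points of $\Sigma(\Gamma,\delta)$
outside $Z$ come from elements $\gamma$ of bounded height. This proves~2).

For 1), we first arrange that
\begin{equation}
\label{proper}
\mu(X-\gamma) \ge c\,(1+h(\gamma)) \quad \text{for all } \gamma \in \Gamma,
\end{equation}
for some $c>0$.
Lift the image of $\Gamma \tensor \Q$ in $(A/G)(\Qbar) \tensor \Q$ linearly to
$A(\Qbar) \tensor \Q$, in such a way that elements of the maximal torus lift to
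the maximal torus.
Let $\Gamma_1 \subset A(\Qbar)$ be the preimage of the lift.
On $\Gamma_1$, the abelian part of $h$ is bounded by a multiple of the abelian
part of $h'$, and the toric part of $h$ is a seminorm.
Hence $h=O(h'+1)$ on $\Gamma_1$, and $\Gamma_1$ satisfies~\eqref{proper}.
Since $\Gamma \subset \Gamma_1+G(\Qbar)$, we have
$\Sigma(\Gamma,\delta) \subset \Sigma(\Gamma_1,\delta)+G(\Qbar)$.
The set $\Sigma(\Gamma_1,\delta)$ is stable under the torsion of $G$,
so its closure is stable under $G$.
We may therefore replace $\Gamma$ by $\Gamma_1$.

If $\Sigma(\Gamma,\delta)$ is dense, it contains a sequence $x_n$ that
eventually leaves every proper closed subset.
Choose $\gamma_n \in \Gamma$ with
$h(x_n-\gamma_n)<(1-\delta)\mu(X-\gamma_n)$.
By \eqref{proper} and Lemma~\ref{large}, $h(\gamma_n)$ is bounded.
Pass to a subsequence so that $\gamma_n$ converges in $\Gamma \tensor \R$.
By subadditivity of $\sqrt h$, the numbers $\mu(X-\gamma_n)$ converge,
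and by~\eqref{proper} their limit is positive.
So for a large fixed $n_0$ and all $n \ge n_0$,
$$h(x_n-\gamma_{n_0}) \le (1-\delta/2)\,\mu(X-\gamma_{n_0}).$$
This contradicts the definition of $\mu(X-\gamma_{n_0})$.
\end{proof}

\begin{rem} (Failure for $\delta=0$.)
Let $E_1$ and $E_2$ be elliptic curves over a number field $k$, given by coprime
Weierstrass cubics, with $E_1(k)$ infinite.
Let $\xi_i$ be their $x$-coordinates, and let $\Lbar_i$ be $\xi_i^*\OO(1)$ with
its canonical metrics and height $h_i$.
Take $h=h_1+h_2$, $\Gamma=E_1(k) \times 0$, and
$$X=\{\, (P,Q) \mid \xi_1(P)=\xi_2(Q) \,\} \subset E_1 \times E_2.$$
This curve has geometric genus $4$, so its normalized height $h_0$ is positive,
by (Z) and the Bogomolov conjecture.
Each $L_i$ has degree $4$ on $X$ and $\Lbar_i^2=0$, so the normalized height of
$X-\gamma$ is $\frac18 \Lbar_1 \cdot \Lbar_2 \cdot (X-\gamma)$.
For $\gamma \in \Gamma$ this equals $h_0+h(\gamma)/2$, by the parallelogram law
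and the symmetry $(P,Q) \mapsto (-P,Q)$.
Thus for $x=(P,Q) \in X$ with $P \in E_1(k)$, and $\gamma=(2P,0)$,
$$\mu(X-\gamma) \ge h_0+2h_1(P), \qquad h(x-\gamma)=h_1(P)+h_2(Q).$$
The difference $h_2(Q)-h_1(P)$ is a sum, over finitely many places $v$,
of continuous functions of $P \in E_1(k_v)$, and it vanishes at $P=0$.
By compactness, the multiples of a nontorsion point accumulate at $0$
in the product of these groups.
So $\Sigma(\Gamma,0)$ is infinite, hence dense in $X$.
\end{rem}

\section{Cones}

Suppose that $X$ has dimension $d \ge 1$ and finite stabilizer,
and that $\Gamma$ has positive finite rank.
The theorem determines how wide the cones of Evertse and R\'emond can be. Put
$$\epsilon(X,\Gamma)=\liminf_{\gamma \in \Gamma,\ h(\gamma) \to \infty}
\frac{\mu(X-\gamma)}{h(\gamma)},$$
which is positive by Lemma~\ref{growth}.
Consider the points $\gamma+z$ of $X$ with $\gamma \in \Gamma$,
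$h(\gamma) \ge H$, and $h(z) \le \epsilon h(\gamma)$.
If $\epsilon<\epsilon(X,\Gamma)$, they are not dense once $H$ is large.
If $\epsilon>\epsilon(X,\Gamma)$, they are dense for every $H$.

Now let $A$ be abelian of dimension $g$, and take $B=A$ and $\Theta=\Theta_0$.
Let $X' \to X$ be a projective birational morphism and $M$ an ample
$\Q$-divisor on $X'$.
Put $\Pi(M)=l\,\Pi_{X'}$, computed for an embedding by $|lM|$.
By Lemma~\ref{average} this depends only on the numerical class of $M$.

\begin{prop}\leavevmode
\begin{itemize}
\item[1)] If $\gamma \in A(\Qbar)$ is killed by no nonzero endomorphism, then
$$\lim_{t \to \infty} \frac{\mu(X-t\gamma)}{t^2}
= h(\gamma)-\inf_{(X',M)} \langle \Pi(M)\gamma,\gamma \rangle,$$
where the infimum is over the pairs for which $\Theta-M$ is $\Q$-effective
on $X'$.
\item[2)] Suppose that $\NS(A)$ has rank one, or that $X$ is a curve in its
Jacobian and $\Theta$ is a multiple of the theta polarization.
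Then $\epsilon(X,\Gamma)=1-d/g$, and one can take $Z=\emptyset$ in the theorem.
\end{itemize}
\end{prop}

\begin{proof}
Let $\bL$ be the system $|3\Theta|$ on $Y=X$, with weights $0$ and level $3$.
For the twist with $p=\gamma$ and $\tau=0$,
$$\tfrac13 h_{\bL,t}(x)=h(x-t\gamma)-t^2h(\gamma)+O(1).$$

1) If $\Theta-M$ is $\Q$-effective, then $h \ge h_M-O(1)$ on a dense open set.
The lower bound follows from (Z) and Lemma~\ref{average},
applied to the system $|lM|$ of level $l$.
The upper bound follows from~\eqref{upper} and part~2) of Lemma~\ref{blowup}
with $V=Y'$.

2) For each $V \subset X$, the endomorphism $3\Pi_V$ has trace $\dim V$
by~\eqref{trace}.
It is a scalar, by the hypothesis on $\NS(A)$ or by Poincar\'e's formula for
the class of the curve.
So $e(V,\bL)=-3h(\gamma)\dim V/g$, which is least for $V=X$.
By Lemmas~\ref{average} and~\ref{roth} and (Z), both $\inf_x h(x-t\gamma)$ and
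$\mu(X-t\gamma)$ are $(1-d/g)\,t^2h(\gamma)+o(t^2)$.
The square roots of both minima are $1$-Lipschitz functions of the center,
and the unit sphere of $\Gamma \tensor \R$ is compact.
Hence both $\inf_x h(x-\gamma)$ and $\mu(X-\gamma)$ are
$(1-d/g+o(1))\,h(\gamma)$ as $h(\gamma) \to \infty$ in $\Gamma$.
\end{proof}

\begin{rem}
The infimum in 1) has the form of the minimal slope introduced by
Datar, Mete, and Song~\cite{dms} for the $J$-equation.
In case 2) the essential minimum is asymptotic to the normalized height,
but this is special.
For the line $x+y=1$ in $\G_m^2$ and $\gamma=(a,1)$, the normalized height of
the translate is $h(a)/2+O(1)$, while its essential minimum is at least
$h(a)-\log 2$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ballay} F.~Balla\"y,
Successive minima and asymptotic slopes in Arakelov geometry,
{\em Compos.\ Math.} {\bf 157} (2021), 1302--1339.

\bibitem{gvf} I.~Ben Yaacov and E.~Hrushovski,
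Globally valued function fields: existential closure, preprint, 2022.

\bibitem{bv} E.~Bombieri and J.~Vaaler, On Siegel's lemma,
{\em Invent.\ Math.} {\bf 73} (1983), 11--32.

\bibitem{bz} E.~Bombieri and U.~Zannier,
Algebraic points on subvarieties of $\G_m^n$,
{\em Internat.\ Math.\ Res.\ Notices} (1995), no.~7, 333--347.

\bibitem{bdpp} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un, and T.~Peternell,
The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension,
{\em J.\ Algebraic Geom.} {\bf 22} (2013), 201--248.

\bibitem{cm} H.~Chen and A.~Moriwaki,
{\em Arakelov geometry over adelic curves},
Lecture Notes in Math.\ {\bf 2258}, Springer, 2020.

\bibitem{dms} V.~Datar, R.~Mete, and J.~Song,
Minimal slopes and bubbling for complex Hessian equations, preprint, 2023.

\bibitem{dp} S.~David and P.~Philippon,
Sous-vari\'et\'es de torsion des vari\'et\'es semi-ab\'eliennes,
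{\em C.\ R.\ Acad.\ Sci.\ Paris S\'er.\ I} {\bf 331} (2000), 587--592.

\bibitem{demailly} J.-P.~Demailly,
Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie,
{\em Ann.\ Inst.\ Fourier} {\bf 35} (1985), no.~4, 189--229.

\bibitem{evertseproduct} J.-H.~Evertse,
An explicit version of Faltings' product theorem and an improvement of
Roth's lemma, {\em Acta Arith.} {\bf 73} (1995), 215--248.

\bibitem{evertsetori} J.-H.~Evertse, Points on subvarieties of tori, in
{\em A panorama of number theory}, Cambridge Univ.\ Press, 2002, 214--230.

\bibitem{ef} J.-H.~Evertse and R.~Ferretti,
A generalization of the Subspace Theorem with polynomials of higher degree, in
{\em Diophantine approximation}, Dev.\ Math.\ {\bf 16}, Springer, 2008,
175--198.

\bibitem{faltings} G.~Faltings, Diophantine approximation on abelian varieties,
{\em Ann.\ of Math.} {\bf 133} (1991), 549--576.

\bibitem{fw} G.~Faltings and G.~W\"ustholz,
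Diophantine approximations on projective spaces,
{\em Invent.\ Math.} {\bf 116} (1994), 109--138.

\bibitem{ggk} Z.~Gao, T.~Ge, and L.~K\"uhne,
The uniform Mordell-Lang conjecture, arXiv:2105.15085.

\bibitem{ge} T.~Ge, Uniform Mordell-Lang plus Bogomolov, arXiv:2202.02497.

\bibitem{hly} Z.~Han, W.~Luo, and J.~Yu,
Uniform Mordell-Lang conjecture for semiabelian varieties, arXiv:2609.17233.

\bibitem{liu} L.~Liu, Mordell-Lang plus geometric Bogomolov, arXiv:2609.38001.

\bibitem{mumford} D.~Mumford, Stability of projective varieties,
{\em Enseign.\ Math.} {\bf 23} (1977), 39--110.

\bibitem{pp} G.~Pareschi and M.~Popa, Regularity on abelian varieties I,
{\em J.\ Amer.\ Math.\ Soc.} {\bf 16} (2003), 285--302.

\bibitem{poonen} B.~Poonen, Mordell-Lang plus Bogomolov, arXiv:math/9808126;
expanded version in {\em Invent.\ Math.} {\bf 137} (1999), 413--425.

\bibitem{remond} G.~R\'emond,
Approximation diophantienne sur les vari\'et\'es semi-ab\'eliennes,
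{\em Ann.\ Sci.\ \'Ecole Norm.\ Sup.} {\bf 36} (2003), 191--212.

\bibitem{vojta} P.~Vojta, Siegel's theorem in the compact case,
{\em Ann.\ of Math.} {\bf 133} (1991), 509--548.

\bibitem{zhangsmall} S.~Zhang, Small points and adelic metrics,
{\em J.\ Algebraic Geom.} {\bf 4} (1995), 281--300.

\bibitem{zhangheights} S.~Zhang,
Heights and reductions of semi-stable varieties,
{\em Compositio Math.} {\bf 104} (1996), 77--105.

\bibitem{zhangdivision} S.~Zhang, Distribution of almost division points,
{\em Duke Math.\ J.} {\bf 103} (2000), 39--46.

\end{thebibliography}

\end{document}
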